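\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\R{\mathbb R}
\def\G{\mathcal G}
\def\T{\mathcal T}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\id}{id}

\title[Bi-Sobolev homeomorphisms in higher dimension]{Approximation of bi-Sobolev homeomorphisms\\ in dimension four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $n\geq 4$ and $1\leq p,q<\lfloor n/2\rfloor$. We determine which homeomorphisms $u\in W^{1,p}$ with $u^{-1}\in W^{1,q}$ can be approximated by diffeomorphisms together with their inverses. Between domains diffeomorphic to a ball, this happens exactly when the Jacobian does not change sign and a rank condition holds; the latter is automatic unless one of the exponents is an integer larger than $1$. If uniform convergence is also required, we give a necessary and sufficient condition on arbitrary open sets. For $p=q=1$, this is the higher-dimensional counterpart of a planar theorem of Pratelli. We also describe the strong closure of the pairs $(v,v^{-1})$, where $v$ is a diffeomorphism of the ball fixing the boundary.
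\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega,\Delta\subseteq\R^n$ be open sets and let $1\leq p,q<\infty$. We call a homeomorphism $u:\Omega\to\Delta$ \emph{bi-Sobolev} if $u\in W^{1,p}_{\rm loc}(\Omega)$ and $u^{-1}\in W^{1,q}_{\rm loc}(\Delta)$. This paper deals with the following problem.

\smallskip\noindent
{\bf Question.} When are there diffeomorphisms $u_j:\Omega\to\Delta$ such that
\begin{equation}\label{conv}
\|u_j-u\|_{W^{1,p}(\Omega)}+\|u_j^{-1}-u^{-1}\|_{W^{1,q}(\Delta)}\longrightarrow 0\,?
\end{equation}

Two necessary conditions are easy to find. The first is that the Jacobian $J_u$ does not change sign on any component of $\Omega$. For the second, let $l=\lfloor q\rfloor$ and let $\Pi(M)$ be the product of the $n-l$ largest singular values of a matrix $M$. If $M$ is invertible then $\Pi(M)\leq|\det M|\,|M^{-1}|^l$, so that
\begin{equation}\label{cov}
\int_E \Pi(Du_j)\leq \int_{u_j(E)}|Du_j^{-1}|^l\,.
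\end{equation}
Applying this to sets on which $J_u=0$, and then exchanging the roles of $u$ and $u^{-1}$, one obtains (see Lemma~\ref{necessary})
\begin{equation}\label{rank}
\begin{aligned}
\rank Du&<n-q &&\text{a.e. on } \{J_u=0\}\,,\\
\rank Du^{-1}&<n-p &&\text{a.e. on } \{J_{u^{-1}}=0\}\,.
\end{aligned}
\end{equation}
Every bi-Sobolev homeomorphism satisfies~\eqref{rank} if neither $p$ nor $q$ is an integer larger than $1$, see Lemma~\ref{automatic}.

Without the convergence of the inverses, our Question is the Ball--Evans problem of nonlinear elasticity~\cite{Ball}. In the plane, it was solved by Iwaniec, Kovalev and Onninen~\cite{IKO} for $p>1$, and by Hencl and Pratelli~\cite{HP} for $p=1$. A solution in dimension three is given in the recent preprints~\cite{OA1,OA2}, which make no claim on the Sobolev convergence of the inverses. For $n\geq4$ and $p<\lfloor n/2\rfloor$ there are counterexamples, due to Hencl and Vejnar~\cite{HV} and to Campbell, Hencl and Tengvall~\cite{CHT}. They are homeomorphisms whose Jacobian changes sign, which cannot happen for $p>\lfloor n/2\rfloor$ by~\cite{HM}.

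The problem with the inverses was raised in~\cite{IKO}, and it is motivated by the fact that elastic energies also penalize compression; see the survey~\cite{H}. In the plane, Daneri and Pratelli~\cite{DP} treated bi-Lipschitz maps, and Pratelli~\cite{P} proved that the approximation is always possible for $p=q=1$. In dimensions three and four, Campbell, D'Onofrio and V\'itek~\cite{CDV} treated maps which are already piecewise affine.

We show that, in the whole range of exponents of~\cite{CHT}, the two necessary conditions are also sufficient. From now on we assume that
\begin{equation}\label{range}
n\geq 4\,,\qquad 1\leq p,q<m:=\lfloor n/2\rfloor\,.
\end{equation}

\begin{main}[Approximation together with the inverse]\label{A}
Let $\Omega$ and $\Delta$ be diffeomorphic to $\R^n$, and let $u:\Omega\to\Delta$ be a bi-Sobolev homeomorphism. Diffeomorphisms satisfying~\eqref{conv} exist if and only if $J_u$ does not change sign and~\eqref{rank} holds.
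\end{main}

The theorem in~\cite{P} also provides uniform convergence and preserves the boundary values. In higher dimension this requires a topological condition. We say that $u$ is \emph{smoothable} if, for all positive continuous functions $\eps$ on $\Omega$ and $\eps^*$ on $\Delta$, there is a diffeomorphism $v:\Omega\to\Delta$ with
\begin{equation}\label{fine}
|v-u|<\eps\ \text{ on }\Omega\,,\qquad |v^{-1}-u^{-1}|<\eps^*\ \text{ on }\Delta\,.
\end{equation}
If $n\geq5$ and $\Omega$ is contractible, then every homeomorphism is smoothable. This follows from the classification of smooth structures and the concordance theorem of Kirby and Siebenmann~\cite[Essays I and IV]{KS}.

\begin{main}[Approximation with uniform convergence]\label{B}
Let $u:\Omega\to\Delta$ be a sense-preserving bi-Sobolev homeomorphism between arbitrary open sets. The following are equivalent.
\begin{enumerate}
\item[(i)] For all $\eps,\eps^*$ as above and every $\eta>0$, there is a diffeomorphism $v:\Omega\to\Delta$ satisfying~\eqref{fine} and
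\[
\|v-u\|_{W^{1,p}(\Omega)}+\|v^{-1}-u^{-1}\|_{W^{1,q}(\Delta)}<\eta\,.
\]
\item[(ii)] $u$ is smoothable, $J_u\geq0$ almost everywhere, and~\eqref{rank} holds.
\end{enumerate}
In particular, if $n\geq5$, $\Omega$ is contractible and $p=q=1$, then {\rm(i)} holds if and only if $J_u\geq0$ almost everywhere.
\end{main}

If $u$ is continuous up to the boundary and $\eps\leq\dist(\cdot,\partial\Omega)$, then $v$ has the same boundary values as $u$. In both theorems, the diffeomorphisms can be triangulated to give locally finite piecewise affine approximations~\cite{IO}.

The proof hardly uses the injectivity of $u$, and it identifies all the possible limits. We call two maps $f\in W^{1,p}_{\rm loc}$ and $w\in W^{1,q}_{\rm loc}$ an \emph{admissible pair} if, for almost every $x$ and almost every $y$,
\begin{equation}\label{adm}
\begin{aligned}
&\text{either } J_f(x)>0 \text{ and } w(f(x))=x\,, &&\text{or } \rank Df(x)<n-q\,;\\
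&\text{either } J_w(y)>0 \text{ and } f(w(y))=y\,, &&\text{or } \rank Dw(y)<n-p\,.
\end{aligned}
\end{equation}

\begin{main}[The closure of the diffeomorphisms]\label{C}
Let $B$ be the unit ball. Consider the pairs $(v,v^{-1})\in W^{1,p}(B)\times W^{1,q}(B)$, where $v$ is a diffeomorphism of $B$ which extends continuously as the identity on $\partial B$. Their strong closure consists exactly of the admissible pairs $(f,w)\in W^{1,p}(B)\times W^{1,q}(B)$ with values in $\overline B$ and with identity traces.
\end{main}

For the closure of planar diffeomorphisms in $W^{1,p}$, see~\cite{DPP}. Theorem~\ref{C} becomes false if~\eqref{range} is relaxed to $p,q\leq m$, see Remark~\ref{sharp}. We do not answer the Question when $p$ or $q$ is at least $m$, and our method gives nothing for $n=3$. Nor do we construct bi-Sobolev maps which violate the necessary conditions.

Let us describe the construction. As in~\cite{P}, we make the map affine on boxes carrying almost all the energy. In the plane, the energy of the inverse on the remaining set is controlled by the identity $\int|Du|=\int|Du^{-1}|$, which is not available here. Instead, we choose skeleta $X$ and $Y$ of dimension $m-1$ in the domain and in the target. By general position, one can prescribe a homeomorphism $g$ on $X$ and, \emph{independently}, $g^{-1}$ on $Y$. We then take $v=S^{-1}\circ g\circ R$, where $R$ and $S$ push most of the space towards $X$ and $Y$. In the limit, the energy of $v$ depends only on $g|_X$, and that of $v^{-1}$ only on $g^{-1}|_Y$.

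Several ingredients are borrowed. Retraction onto a skeleton is a basic tool for Sobolev maps between manifolds~\cite{W,HL}, and the averaging arguments go back to~\cite{FF}. Stretching between a skeleton and its dual comes from engulfing~\cite{St}. In~\cite{OA1}, a radial collapse is used to make uncontrolled topological fillings cheap for the direct map. The freedom of moving low-dimensional sets is also behind the examples of~\cite{HV,CHT}.

Section~\ref{prelim} collects some known facts. In Section~\ref{pairs} we prove the necessity of our conditions and construct the boxes. Section~\ref{skeleta} contains the constructions of $g$ and $R$, and the theorems are proved in Section~\ref{approx}.

\section{Preliminaries and known facts}\label{prelim}

We put $k=m-1$, so that
\begin{equation}\label{dim}
p,q<k+1\,,\qquad 2k+2\leq n\,.
\end{equation}
Constants $C$ depend only on $n,p,q$, while constants $C'$ may depend on the objects already fixed and on the compact set under consideration. Diffeomorphisms are $C^\infty$ unless otherwise stated. A \emph{box} is a closed rectangular parallelepiped with arbitrary axes. Closedness and local finiteness are relative to $\Omega$, and polyhedra are closed and locally finite. A map on a polyhedron is \emph{piecewise smooth} if it is smooth on each closed simplex of some triangulation.

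A \emph{weight} is a positive continuous function. An approximation is \emph{fine} if its error can be made pointwise smaller than any prescribed weight; it is \emph{fine in $W^{1,\infty}$} if this also holds for the first derivatives. A \emph{gauge} on $\Omega$ is a $1$-Lipschitz weight $\rho\leq\dist(\cdot,\partial\Omega)$, the last condition being void for $\Omega=\R^n$. For a weight $\Lambda$ we write
\[
d_p(f,f')=\int_\Omega\Lambda\,\big(|f-f'|^p+|Df-Df'|^p\big)\,.
\]
We use the following standard facts.

\smallskip\noindent{\bf (F1)} If $f\in W^{1,p}_{\rm loc}(\Omega)$, almost all of $\Omega$ is covered by countably many disjoint compact sets, on each of which $f$ and $Df$ agree with a $C^1$ map and its derivative. Moreover, for almost every $x$, the first-order expansion $A$ of $f$ at $x$ satisfies
\begin{equation}\label{diff}
\int_{B(x,s)}|Df-DA|^p+s^{-p}|f-A|^p=o(s^n)\,.
\end{equation}
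See~\cite[Chapter 6]{EG}. In particular, the restriction of $f$ to $\{J_f\neq0\}$ pulls null sets back to null sets, so~\eqref{adm} does not depend on the representatives.

\smallskip\noindent{\bf (F2)} A sense-preserving germ $\phi$ of a diffeomorphism fixing $0$ extends to a diffeomorphism which is the identity outside a prescribed ball around $0$. To see this, join $\phi$ to $D\phi(0)$ through the maps $\phi(sx)/s$, join $D\phi(0)$ to the identity through invertible matrices, and cut off the velocity field. Similarly, given a box $Q$ and an interior point $o$, every contracting homothety centered at $o$ agrees near $Q$ with a diffeomorphism supported in a prescribed neighbourhood of $Q$. We call this diffeomorphism a \emph{contraction} of $Q$. These are the ingredients of the disc theorem~\cite{Pa}.

\smallskip\noindent{\bf (F3)} A piecewise smooth map on a polyhedron can be approximated finely in $W^{1,\infty}$ by piecewise affine maps, without changing it on a subpolyhedron where it is piecewise affine. In the compact case this is the secant approximation~\cite[Section 9]{Mu}. In general, subtract the vertex interpolation and decompose the remainder by a piecewise affine partition of unity.

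\smallskip
Our approximations will first be locally bi-Lipschitz, but of a kind which is easy to smooth. Let $V:[0,1]\times\Omega\to\R^n$ be Borel, locally bounded, and locally Lipschitz in space uniformly in time. Assume that all its trajectories exist in $\Omega$ on the whole interval $[0,1]$. We then call its time-one map a \emph{flow map}. Let $\G$ be the group generated by the flow maps and the diffeomorphisms of $\Omega$.

\begin{lemma}\label{smoothing}
Given $g\in\G$ and a weight $\Lambda$, there are diffeomorphisms $v$ of $\Omega$ such that $v$ and $v^{-1}$ approximate $g$ and $g^{-1}$ finely, and $d_p(v,g)+d_q(v^{-1},g^{-1})$ is arbitrarily small.
\end{lemma}
\begin{proof}
Flow maps form a group, invariant under conjugation by diffeomorphisms. Hence $g$ is the composition of one diffeomorphism and one flow map, and it suffices to treat the latter. Let $\Phi_s$ be the flow of $V$, and write $V$ as a locally finite sum of compactly supported fields.

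Mollify one summand in space, obtaining fields $V^\eps$ with flows $\Phi^\eps_s$. Only a compact family of trajectories is affected. By the Gronwall lemma, $\Phi_s^\eps\to\Phi_s$ uniformly, and the bi-Lipschitz constants are bounded on compact sets. Consequently $DV^\eps(s,\Phi_s^\eps)\to DV(s,\Phi_s)$ in measure, with local bounds. Since
\[
D\Phi^\eps_s=I+\int_0^s DV^\eps(\theta,\Phi_\theta^\eps)\,D\Phi_\theta^\eps\,d\theta\,,
\]
the Gronwall lemma gives $D\Phi_1^\eps-D\Phi_1\to0$ in $L^a$ for every finite $a$. The same applies to the inverses.

Now mollify the summands one after the other, with summable errors, so that the total change of the trajectories is finely small. Each compact family of trajectories is then changed finitely many times. The final field is smooth in space, and its time-one map is the required $v$.
\end{proof}

\section{Properties of admissible pairs}\label{pairs}

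We start by showing that admissibility is necessary.

\begin{lemma}\label{necessary}
Let $f:\Omega\to\Delta$ and $w:\Delta\to\Omega$ be in $W^{1,p}_{\rm loc}$ and $W^{1,q}_{\rm loc}$. Assume that $v_j:\Omega\to\Delta$ are sense-preserving diffeomorphisms with $v_j-f\to0$ in $W^{1,p}$ and $v_j^{-1}-w\to0$ in $W^{1,q}$. Then $(f,w)$ is admissible. The same holds for the limits in Theorem~\ref{C}.
\end{lemma}
\begin{proof}
Clearly $J_f\geq0$. Passing to a subsequence, we can cover almost all of $\Omega$ by compact sets $E$ on which $v_j\to f$ and $Dv_j\to Df$ uniformly, and either $J_f=0$ or $J_f\geq c>0$. For large $j$, the sets $v_j(E)$ lie in a fixed bounded set on which $|w|^q+|Dw|^q$ is integrable. In the case of Theorem~\ref{C} this set is $B$.

If $J_f=0$ on $E$, then $|v_j(E)|\to0$. By equi-integrability, the right-hand side of~\eqref{cov}, written for $v_j$, tends to $0$. Thus $\Pi(Df)=0$ almost everywhere on $E$, which means that $\rank Df\leq n-\lfloor q\rfloor-1<n-q$.

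If $J_f\geq c$ on $E$, the images of the Lebesgue measure on $E$ under $v_j$, for large $j$, have density at most $2/c$, and so does its image under $f$. Approximating $w$ in $L^1$ by continuous maps, we get $w\circ v_j\to w\circ f$ in $L^1(E)$. Since
\[
\int_E|w(v_j(x))-x|\,dx\leq\frac 2c\int_{v_j(E)}|w-v_j^{-1}|\longrightarrow0\,,
\]
we have $w\circ f=\id$ almost everywhere on $E$. The second line of~\eqref{adm} is symmetric.
\end{proof}

\begin{lemma}\label{structure}
Let $(f,w)$ be admissible. There are countably many disjoint compact sets $K_j$, and sense-preserving $C^1$ diffeomorphisms $\phi_j$ defined near them, with the following properties. The sets $K_j^*=\phi_j(K_j)$ are disjoint, $f=\phi_j$ on $K_j$, and $w=\phi_j^{-1}$ on $K_j^*$. Moreover $\rank Df<n-q$ almost everywhere outside $\bigcup K_j$, and $\rank Dw<n-p$ almost everywhere outside $\bigcup K_j^*$.
\end{lemma}
\begin{proof}
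By (F1) and the inverse function theorem, almost all of $\{J_f>0\}$ is covered by disjoint compact sets $K_j$ on which $f$ agrees with such a $\phi_j$ and $w\circ f=\id$. Only the last claim needs a proof. Almost all of $\{J_w>0\}$ is covered by compact sets on which $w$ agrees with a $C^1$ diffeomorphism $\psi$ and $f\circ w=\id$. On the image of such a set $f=\psi^{-1}$, so $J_f>0$ almost everywhere there. Hence almost every $y\in\{J_w>0\}$ satisfies $w(y)\in\bigcup K_j$, and then $y=f(w(y))\in\bigcup K_j^*$.
\end{proof}

The second part of the next lemma is proved in~\cite{HMPS} for $q=1$; see~\cite{Ol} for larger exponents. We include the short argument.

\begin{lemma}\label{automatic}
Let $u$ be a bi-Sobolev homeomorphism. The pair $(u,u^{-1})$ is admissible if and only if $J_u\geq0$ almost everywhere and~\eqref{rank} holds. The first line of~\eqref{rank} always holds if $q=1$ or $q$ is not an integer, and the second one under the same assumption on $p$.
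\end{lemma}
\begin{proof}
As in the last proof, if $J_{u^{-1}}<0$ on a set of positive measure, then the same is true for $J_u$. This gives the first claim.

Let $l=\lfloor q\rfloor$ and suppose that the first line of~\eqref{rank} fails. By (F1), there is a compact set $K$ with $|K|>0$ on which $u$ agrees with a $C^1$ map $\phi$ such that $J_\phi=0$ and, up to relabelling, $(\phi_1,\dots,\phi_{n-l})$ has rank $n-l$. Then $|u(K)|=0$. Let $P_c=\{c\}\times\R^l$. By the coarea formula, $\mathcal H^l(K\cap u^{-1}(P_c))>0$ for a set of $c\in\R^{n-l}$ of positive measure.

However, for almost every $c$ the set $u(K)\cap P_c$ is $\mathcal H^l$-null, and the restriction of $u^{-1}$ to $P_c$ is a continuous $W^{1,q}_{\rm loc}$ map. Such a map preserves $\mathcal H^l$-null sets, by absolute continuity if $l=1$ and by the Morrey inequality if $q>l$. This is a contradiction.
\end{proof}

All the theorems will be reduced to an admissible pair $(f,w)$ of maps from $\Omega$ to itself, in one of the following two cases:
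\begin{enumerate}
\item[(I)] $|f-\id|\leq r$ and $|w-\id|\leq r$, where $r=\kappa\rho$ for a gauge $\rho$;
\item[(II)] $\Omega=\R^n$, $f$ is a homeomorphism and $w=f^{-1}$; here we put $r=1$.
\end{enumerate}
The constant $\kappa>0$ is small with respect to the finitely many constants $C$ which will appear in bounds of the form $Cr$. Thus, in case (I), maps within $Cr$ of the identity can be composed, and homeomorphisms can be inverted, at the price of increasing $C$. In both cases, a map within $Cr$ of $f$ or $w$ takes its values in $\Omega$, and it preserves relative compactness under both images and preimages.

\begin{prop}\label{model}
Let $(f,w)$ be as in {\rm(I)} or {\rm(II)}, let $\Lambda$ be a weight and let $\delta>0$. There exist
\begin{itemize}
\item two locally finite families of disjoint boxes, $\{Q_i\}$ and $\{Q_i^*\}$, with unions $Q$ and $Q^*$, and sense-preserving affine maps $A_i$ with $A_i(Q_i)=Q_i^*$;
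\item closed sets $\Sigma$ and $\Sigma^*$, each contained in countably many smooth submanifolds of codimension $m$;
\item smooth maps $F:\Omega\setminus\Sigma\to\Omega$ and $G:\Omega\setminus\Sigma^*\to\Omega$,
\end{itemize}
such that
\begin{enumerate}
\item[(i)] $F=A_i$ near $Q_i$, and $F^{-1}(Q_i^*)=Q_i$;
\item[(ii)] $|F-f|\leq Cr$, and $\diam Q_i\leq\min_{Q_i}r$;
\item[(iii)] $\displaystyle\int_Q\Lambda\big(|F-f|^p+|DF-Df|^p\big)+\int_{\Omega\setminus Q}\Lambda\big(1+r^p+|DF|^p+|Df|^p\big)<\delta$.
\end{enumerate}
The same holds with $G,w,q,A_i^{-1},Q_i^*,Q_i$ in place of $F,f,p,A_i,Q_i,Q_i^*$.
\end{prop}
\begin{proof}
Enlarging $\Lambda$, we can ignore the terms $r^p$ and $r^q$. We shall modify $(f,w)$ several times. At each stage of Steps I and II, the current pair $(f',w')$ comes with the following sets. There is an open set $O$ on which $f'$ is locally affine with positive determinant and $w'\circ f'=\id$. There is a locally finite family of disjoint, relatively compact open subsets of $\Omega\setminus O$, called \emph{patches} of $f'$, on each of which $f'$ is affine with rank less than $n-q$. Finally, there is an analogous family of patches of $w'$ in $\Omega\setminus f'(O)$. The \emph{defect} is the integral of $\Lambda(1+|Df'|^p)$ outside $O$ and the patches of $f'$, plus the integral of $\Lambda(1+|Dw'|^q)$ outside $f'(O)$ and the patches of $w'$.

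\smallskip\noindent{\bf Step I.} \emph{There is such a pair with arbitrarily small defect and arbitrarily small $d_p(f',f)+d_q(w',w)$.}

Subdivide the sets of Lemma~\ref{structure} by a Whitney decomposition of $\Omega$, and keep finitely many compact pieces in each cube. We obtain locally finite families, still called $K_j$ and $K_j^*$. Add to the first one a locally finite family of disjoint compact sets $L_j$ on which $\rank Df<n-q$, and to the second one analogous sets $L_j^*$. We can arrange that the uncovered parts are arbitrarily small for the measures $\Lambda(1+|Df|^p)\,dx$ and $\Lambda(1+|Dw|^q)\,dy$. Within each of the two families, the sets have disjoint neighbourhoods, so we can treat them separately with summable errors.

Consider one set $K_j$ and fix a small $\theta>0$. For almost every $x\in K_j$, the expansion $A$ of $\phi_j$ at $x$ satisfies~\eqref{diff}, and $A^{-1}$ satisfies the analogous estimate for $w$ at $\phi_j(x)$. Let $B$ be a small ball centered at $x$, so that $A((1-\theta)B)\subset\phi_j(B)$. Let $\chi$ be a standard cut-off function, equal to $1$ on $(1-2\theta)B$ and supported in $(1-\theta)B$. Put
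\[
f'=f+\chi\,(A-f)\ \text{ on } B\,,\qquad w'=w+(\chi\circ A^{-1})(A^{-1}-w)\ \text{ on }\phi_j(B)\,.
\]
By~\eqref{diff}, both errors are $o(|B|)$. By the Vitali theorem, finitely many disjoint balls of this kind cover $K_j$ up to an arbitrarily small measure, with arbitrarily small total error. We put the open balls $(1-2\theta)B$ in $O$. If $\theta$ is small, the parts of $K_j$ outside $O$ and of $K_j^*$ outside $f'(O)$ have small measure.

On $L_j$ we do the same for $f$ only, and declare the balls $(1-2\theta)B$ to be patches. We treat $L_j^*$ symmetrically. If the balls are small enough, $|f'-f|$ and $|w'-w|$ are at most $3r$. Moreover, on every patch $P$ of $f'$, with affine map $A$,
\begin{equation}\label{patch}
|w(y)-x|\leq4r(y)\qquad\text{whenever $x\in\overline P$ and $|y-A(x)|$ is small enough,}
\end{equation}
and symmetrically. These bounds follow from the assumption in case (I), and from continuity and $w\circ f=\id$ in case (II).

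\smallskip\noindent{\bf Step II.} \emph{Removal of the patches.}

Let $P$ be a patch of $f'$, on which $f'=A$ has rank $d<n-q$. Write $DA=U_1\operatorname{diag}(\lambda_1,\dots,\lambda_d,0,\dots,0)U_2$, with $\lambda_j>0$ and $U_1,U_2\in SO(n)$. For $\eps>0$, define $A_\eps$ by replacing the zeros by $\eps$. Take an open set $P'\Subset P$ filling almost all of $P$, and $\chi\in C^\infty_c(P;[0,1])$ equal to $1$ on $P'$. Set
\[
f_\eps=f'+\chi\,(A_\eps-A)\,,\qquad w_\eps=w'+(\chi\circ A_\eps^{-1})(A_\eps^{-1}-w')\,.
\]
Then $f_\eps-f'\to0$ in $W^{1,\infty}$. The map $w'$ is changed only on the compact set $E_\eps=A_\eps(\operatorname{spt}\chi)$, whose measure is at most $C'\eps^{n-d}$. Therefore
\[
d_q(w_\eps,w')\leq C'\eps^{n-d-q}+C'\int_{E_\eps}|Dw'|^q\longrightarrow0\,.
\]
This is where the rank condition is used.

We now discard the patch $P$, remove $E_\eps$ from the patches of $w'$, and replace $O$ by $P'\cup(O\setminus f'^{-1}(E_\eps))$. The new sets have the required properties for $(f_\eps,w_\eps)$. The sets $E_\eps$ lie in shrinking neighbourhoods of the compact null set $A(\overline P)$, and $f'$ is a local diffeomorphism on $O$. Hence the sets $O\cap f'^{-1}(E_\eps)$, which lie in a fixed compact set, have measure tending to $0$. So the increase of the defect is as small as we wish, if we choose first $P'$ and then $\eps$.

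The patches of $w'$ are removed symmetrically. We treat all the patches in a sequence, with summable errors. Every compact set is affected finitely many times, so we end with a pair $(f',w')$ without patches. The bounds $|f'-f|\leq 4r$ and $|w'-w|\leq4r$ are preserved throughout, by~\eqref{patch} and by the convexity of balls.

\smallskip\noindent{\bf Step III.} \emph{The choice of the boxes.}

Call a box \emph{good} if at least $m$ of its $n$ side lengths are equal to the smallest one. Let $A$ be affine, with singular values $0<\lambda_1\leq\dots\leq\lambda_n$. Consider a box whose sides are parallel to the singular directions and have lengths proportional to $\max\{1,\lambda_m/\lambda_j\}$. It is good, because $n-m+1\geq m$. Its image has sides proportional to $\max\{\lambda_j,\lambda_m\}$, so it is good as well.

We can thus choose a locally finite family of disjoint boxes $Q_i\subset O$, with $f'=A_i$ near $Q_i$, such that $Q_i$ and $Q_i^*=A_i(Q_i)$ are good and as small as required in (ii). We can also ensure that the defect stays small when $O$ is replaced by $Q$. The boxes $Q_i^*$ are disjoint, since $f'$ is injective on $O$. Mollifying away from the boxes, we may assume that $f'$ and $w'$ are smooth.

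\smallskip\noindent{\bf Step IV.} \emph{Pushing the rest of the image out of the boxes.}

Up to a similarity, $Q_i^*=\prod_j[-s_j,s_j]$, where all $s_j\geq 1$ and $s_1=\dots=s_m=1$. Let $\nu$ be the nearest point projection onto $\prod_j[1-s_j,s_j-1]$. For $c\in[-\frac12,\frac12]^m$, let $\varpi_c$ be the radial projection of $[-1,1]^n$ from $(c,0)$ onto its boundary, and put
\[
\pi_c(y)=\nu(y)+\varpi_c(y-\nu(y))\,.
\]
Since $\varpi_c$ preserves the signs of the last $n-m$ coordinates, $\pi_c$ takes values in $\partial Q_i^*$, and it is the identity there. Let $y'$ denote the first $m$ coordinates of $y$. Then $\pi_c$ is defined outside a compact subset of $\{y'=c\}$ lying in the interior of $Q_i^*$, and $|D\pi_c(y)|\leq C/|y'-c|$. As $p<m$, the average of $|y'-c|^{-p}$ over $c$ is bounded. By this and by the Sard theorem, there is a regular value $c=c_i$ of $y'\circ f'$ such that
\[
\int_{f'^{-1}(Q_i^*)\setminus Q_i}\Lambda\,|D(\pi_{c_i}\circ f')|^p\leq C\int_{f'^{-1}(Q_i^*)\setminus Q_i}\Lambda\,|Df'|^p\,.
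\]
These domains of integration are disjoint subsets of $\Omega\setminus Q$. We replace $f'$ by $\pi_{c_i}\circ f'$ on each of them. The new map is locally Lipschitz outside a set $\Sigma$ as in the statement. It equals $A_i$ near $Q_i$, and it sends no point outside $Q_i$ to the interior of $Q_i^*$. We do the same for $w'$.

Finally, we shrink the boxes slightly, and we approximate the two maps finely by maps $F$ and $G$ which are smooth outside $\Sigma$ and $\Sigma^*$, with small Sobolev error and without changing them on the original boxes. Then (i) and (ii) hold. The left-hand side of (iii) is bounded by $C$ times the sum of the defect and of the previous errors, so (iii) holds too.
\end{proof}

\section{Constructions on the skeleta}\label{skeleta}

\subsection{Prescribing a map and its inverse}
Homotopic embeddings of a $k$-dimensional polyhedron are isotopic when $2k+2\leq n$. We need the following version of this classical fact.

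\begin{lemma}\label{isotopy}
Let $X,Y\subset\Omega$ be polyhedra of pure dimension $k$, and let $Z$ be their abstract disjoint union. Let $H_0,H_1:Z\to\Omega$ be proper and piecewise smooth. Let $D\subset\Omega$ be closed and let $Z_1\subset Z$ be a subpolyhedron. Assume that
\begin{enumerate}
\item[(a)] $H_0|_X$ and $H_1|_Y$ are restrictions of diffeomorphisms of $\Omega$, and $H_j(X)\cap H_j(Y)=\emptyset$ for $j=0,1$;
\item[(b)] $|H_1-H_0|\leq\eps\,\rho\circ H_0$, for a gauge $\rho$ and some $0<\eps\leq1/10$;
\item[(c)] on $Z_1$, the map $H_0=H_1$ is a piecewise affine embedding, and for $z\in\overline{Z\setminus Z_1}$ the segment $[H_0(z),H_1(z)]$ does not meet $D$.
\end{enumerate}
Then there are flow maps $\Phi$, with $\Phi=\id$ on $D$ and $|\Phi-\id|\leq C\eps\rho$, such that $\Phi\circ H_0$ approximates $H_1$ on $X$, and $\Phi^{-1}\circ H_1$ approximates $H_0$ on $Y$, finely in $W^{1,\infty}$. Moreover, $\Phi$ is smooth near $\mathcal H^k$-almost every point of $H_0(X)$, and $\Phi^{-1}$ is smooth near $\mathcal H^k$-almost every point of $H_1(Y)$.
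\end{lemma}
\begin{proof}
{\bf Step I.} \emph{An isotopy of $Z$.}

By (F3), we approximate $H_0$ and $H_1$ by maps $H_0'$ and $H_1'$ which agree with them on $Z_1$ and are affine on the simplices of a triangulation. After a barycentric subdivision, $Z_1$ is a subcomplex containing every simplex whose vertices belong to it. Call the vertices outside $Z_1$ \emph{free}, and put $H'_s=(1-s)H_0'+sH_1'$.

By a small perturbation of the values at the free vertices, we achieve the following. For any two simplices, any free vertex $e$ of one of them and any $s\in[0,1]$, the point $H_s'(e)$ is not in the affine hull of the images of the other vertices of the two simplices. Indeed, this hull has dimension at most $2k$. So the forbidden values of $(H_0'(e),H_1'(e))$ form a semialgebraic set of dimension at most $n+2k+1<2n$, and there are countably many conditions.

Let $z,z'$ belong to the two simplices, and let $t_e$ be the barycentric coordinate of a free vertex $e$. The hull above has constant dimension, so it depends continuously on $s$. Projecting orthogonally to it, we get
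\[
|t_e(z)-t_e(z')|\leq C'\,|H_s'(z)-H'_s(z')|\,.
\]
If $H'_s(z)=H'_s(z')$, then $z$ and $z'$ have the same coordinates at the free vertices, and the injectivity on $Z_1$ gives $z=z'$. Hence each $H'_s$ is an embedding. Since only the free vertices move, we also have
\begin{equation}\label{velocity}
|\partial_sH'_s(z)-\partial_sH'_s(z')|\leq C'\,|H'_s(z)-H'_s(z')|\,.
\end{equation}

We add a stage before this isotopy, in which $X$ moves linearly from $H_0$ to $H_0'$ while $Y$ rests at $H_0'$. We also add a final stage, in which $Y$ moves linearly from $H_1'$ to $H_1$ while $X$ rests at $H_1'$. If the approximations are fine enough in $W^{1,\infty}$, then by (a) these two stages consist of embeddings which are locally bi-Lipschitz, uniformly in time. So~\eqref{velocity} holds for them too. In all three stages $Z_1$ is at rest, the speed is at most $2\eps\rho$, and the track of $\overline{Z\setminus Z_1}$ is a closed set disjoint from $D$.

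\smallskip\noindent{\bf Step II.} \emph{Extension of the velocity.}

Let $H'_s$ now denote any of the three stages. For each $k$-simplex $\sigma$, choose a smooth field $V_\sigma$ with $V_\sigma(s,H'_s(z))=\partial_sH'_s(z)$ for $z\in\sigma$. Put
\[
d_\sigma(s,x)=\dist(x,H'_s(\sigma))\,,\qquad d=\min_\sigma d_\sigma\,,\qquad\lambda_\sigma=(2d-d_\sigma)^+\,.
\]
Near the track of $Z$ in $[0,1]\times\Omega$, define $V=\sum\lambda_\sigma V_\sigma/\sum\lambda_\sigma$ where $d>0$, and let $V$ be the velocity of the isotopy where $d=0$. The sums are locally finite, and the normalized coefficients have gradient at most $C'/d$. By~\eqref{velocity}, $|V_\sigma-V_{\sigma'}|\leq C'd$ wherever $\lambda_\sigma$ and $\lambda_{\sigma'}$ are positive. Thus $V$ is locally Lipschitz in space, uniformly in time. Near the trajectory of an interior point of $\sigma$ we have $V=V_\sigma$, so $V$ is smooth there.

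Multiply $V$ by a smooth cut-off function equal to $1$ near the track of $\overline{Z\setminus Z_1}$. If its support is close enough to this track, the new field vanishes on $D$ and is bounded by $3\eps\rho$. In particular, its trajectories exist for all times. It still agrees with the velocity on the whole track of $Z$, so its flow extends the isotopy.

The composition $\Phi$ of the three flow maps satisfies $\Phi\circ H_0=H_1'$ on $X$ and $\Phi\circ H_0'=H_1$ on $Y$, and it has all the required properties.
\end{proof}

In case (II), assumption (b) will be obtained by a change of coordinates.

\begin{lemma}\label{squeeze}
Let $Z$ be a polyhedron of dimension at most $k$, let $H_0,H_1:Z\to\R^n$ be proper and piecewise smooth, and let $0<\eps<1$. There is a sense-preserving diffeomorphism $\Theta$ of $\R^n$ with $|\Theta\circ H_1-\Theta\circ H_0|\leq\eps(1+|\Theta\circ H_0|)$.
\end{lemma}
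\begin{proof}
The set $E=H_0(Z)\cup H_1(Z)$ is closed. Since $k<n-1$, it misses a half-line $\{se:s\geq1\}$ with $|e|=1$. On each sphere $\{|x|=s\}$, flow along the meridians from $se$ towards $-se$, for a time which depends smoothly on $s$ and vanishes for $s\leq1$. If this time is large enough, $E\cap\{|x|\geq2\}$ is moved into the cone of half-angle $\eps/10$ around $-e$.

By properness, there are radii $2=s_0<s_1<\dots\to\infty$ such that, if one of $|H_0(z)|$ and $|H_1(z)|$ is at most $s_j$, then the other is at most $s_{j+1}$. It remains to compose with a radial diffeomorphism taking each radius $s_j$ to $\frac{\eps}{10}(1+\frac\eps{10})^j$.
\end{proof}

\begin{prop}\label{realize}
In the setting of Proposition~\ref{model}, let $Q_i'$ be a box in the interior of $Q_i$, for each $i$. Let $X,Y\subset\Omega$ be polyhedra of pure dimension $k$ such that
\begin{equation}\label{generic}
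X\cap\Sigma=Y\cap\Sigma^*=F(X)\cap Y=G(Y)\cap X=\emptyset\,.
\end{equation}
There are maps $g\in\G$, with $g=A_i$ on each $Q_i'$, such that $g$ approximates $F$ on $X$ and $g^{-1}$ approximates $G$ on $Y$, finely in $W^{1,\infty}$. The maps $g$ and $g^{-1}$ are smooth near $\mathcal H^k$-almost every point of $X$ and of $Y$, respectively. In case {\rm(I)}, $|g-\id|\leq Cr$.
\end{prop}
\begin{proof}
{\bf Step I.} \emph{There is a diffeomorphism $g_1$ of $\Omega$ with $g_1=A_i$ on each $Q_i$.}

Let $x_i$ be the center of $Q_i$. In case (I), join $x_i$ to $A_i(x_i)$ by almost straight smooth paths, no two of which are at the same point at the same time. Extend their velocities by cut-off functions. The resulting flow gives a diffeomorphism $\gamma$ with $\gamma(x_i)=A_i(x_i)$ and $|\gamma-\id|\leq Cr$. In case (II) we do the same, with the gauge $1+|x|$, in the coordinates given by Lemma~\ref{squeeze} for a discrete set $Z$.

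By (F2), we can assume that $\gamma=A_i$ near $x_i$. Let $\alpha$ and $\alpha^*$ be contractions of all the boxes $Q_i$, respectively $Q_i^*$, towards their centers. We take them supported in small disjoint neighbourhoods, with the same ratio for $Q_i$ and $Q_i^*$. If the ratios are small enough, $g_1=(\alpha^*)^{-1}\circ\gamma\circ\alpha$ is as required. In case (I), $|g_1-\id|\leq Cr$.

\smallskip\noindent{\bf Step II.} \emph{Correction on the polyhedra.}

On the disjoint union $Z$ of $X$ and $Y$, define
\[
H_0=\begin{cases}\id&\text{on }X,\\ G&\text{on }Y,\end{cases}\qquad\qquad
H_1=\begin{cases}g_1^{-1}\circ F&\text{on }X,\\ g_1^{-1}&\text{on }Y.\end{cases}
\]
These maps are proper and satisfy (a). By Proposition~\ref{model}~(i), the sets $H_0^{-1}(Q)$ and $H_1^{-1}(Q)$ coincide. On this set $H_0=H_1$, and this map is a piecewise affine embedding by~\eqref{generic}.

Let $\Theta$ be the identity in case (I), and the map of Lemma~\ref{squeeze} with $\eps=1/10$ in case (II). The union $\mathcal N$ of the segments $[\Theta H_0(z),\Theta H_1(z)]$ is closed, and it is a null set because $k+1<n$. Choose an interior point $o_i$ of $Q_i'$ with $\Theta(o_i)\notin\mathcal N$. By (F2), we can make $\Theta$ affine near each $o_i$ without changing $\Theta\circ H_0$ and $\Theta\circ H_1$.

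Take boxes $Q_i'\Subset Q_i''\Subset Q_i$. Let $\alpha'$ be a contraction of each $Q_i''$ towards $o_i$, supported in the interior of $Q_i$, and put $\Psi=\Theta\circ\alpha'$. For small ratios, $\Psi$ is affine on each $Q_i''$, and the closed set $D=\Psi(\bigcup Q_i')$ misses $\mathcal N$.

Lemma~\ref{isotopy} applies to $\Psi\circ H_0$ and $\Psi\circ H_1$, with $Z_1=H_0^{-1}(\bigcup Q_i'')$. Indeed, if $H_0(z)\notin Q$, then $\alpha'$ fixes both $H_0(z)$ and $H_1(z)$, so the corresponding segment satisfies (b) and lies in $\mathcal N$. Otherwise the segment is a single point, which is outside $D$ when $z\in\overline{Z\setminus Z_1}$. In case (I), we can take $\eps=C\kappa$ in (b). The map $g=g_1\circ\Psi^{-1}\circ\Phi\circ\Psi$ has the required properties.
\end{proof}

\subsection{Pushing towards a skeleton}
Starting from a Whitney decomposition into dyadic cubes, one obtains a locally finite triangulation of $\Omega$ by uniformly non-degenerate simplices. Neighbouring simplices have comparable diameters, and the diameters can be taken smaller than any given weight. Let $S$ be its $k$-skeleton, and let $\T$ be the family of the $n$-simplices of its barycentric subdivision.

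Each $T\in\T$ has vertices $e_0,\dots,e_n$, where $e_j$ is the barycenter of a $j$-simplex. We write its points as
\[
x=(1-t)\,\xi+t\,\zeta\,,\qquad\xi\in[e_0,\dots,e_k]\subset S\,,\quad\zeta\in[e_{k+1},\dots,e_n]\,,\quad t\in[0,1]\,.
\]
These coordinates agree on common faces, and $S=\{t=0\}$. The functions $t$, $(1-t)\xi$ and $t\zeta$ are affine on $T$, and the volume element is a constant multiple of $(1-t)^kt^{n-k-1}\,dt\,d\xi\,d\zeta$. Put
\[
W=t^{-1-1/m}\,,
\]
a continuous function from $\Omega$ to $[1,\infty]$. We have $p<k+1$ and $(1+1/m)p<m+1\leq n-k$. Hence
\begin{equation}\label{integrable}
\int_T(1-t)^{-p}+\int_TW^p\leq C|T|\,,
\end{equation}
and the same holds for $q$.

Let $a:\Omega\to[0,1]$ be continuous and affine on each $T$. Define
\[
R_a(x)=\frac{(1-t)\,\xi+\omega t\,\zeta}{N}\,,\qquad\text{where }\ \omega=a(\zeta)^m\,,\quad N=1-t+\omega t\,.
\]
This makes sense for $t<1$, and everywhere if $a>0$. Notice that $R_a=\id$ on the simplices where $a\equiv1$, and $R_a=\xi$ on those where $a\equiv0$.

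\begin{lemma}\label{collapse}
If $a>0$, then $R_a$ is a flow map which preserves every $T\in\T$, and
\begin{equation}\label{DR}
|DR_a|\leq\frac CN\leq\frac C{1-t}\,,\qquad|DR_a^{-1}|\leq CW\,.
\end{equation}
Let $\gamma$ be a locally bi-Lipschitz homeomorphism of $\Omega$ with $\gamma(S)\cap S=\emptyset$. Then the functions
\[
I_a=W(\gamma\circ R_a)^p\,|D(\gamma\circ R_a)|^p\,,\qquad a>0\,,
\]
are equi-integrable on each $T\in\T$. The same holds with $q$ in place of $p$.
\end{lemma}
\begin{proof}
We can assume that $T$ has unit diameter and contains the origin. Then $|D\zeta|\leq C/t$, so $|D\omega|\leq C\omega^{1-1/m}/t$. The map $R_a$ keeps $\xi$ and $\zeta$ fixed, and it replaces $t$ by $\omega t/N$. It is the time-one map of the field $t(1-t)(\zeta-\xi)\log\omega$, which is locally Lipschitz because of the factor $t$.

The numerator of $R_a$ and the function $N$ have bounded derivatives. This gives the first estimate in~\eqref{DR}. Next,
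\[
R_a^{-1}(x)=\frac{\omega(1-t)\,\xi+t\,\zeta}{N'}\,,\qquad N'=\omega(1-t)+t\geq\max\{\omega,t\}\,.
\]
Therefore $|DR_a^{-1}|\leq C(1+|D\omega|)/N'\leq Ct^{-1-1/m}$.

From the expression of the volume element, the Jacobian of $R_a$ is $J=\omega^{n-k}N^{-n-1}$. Since $t\circ R_a\leq\omega/N$ and $N\leq1$, we get
\begin{equation}\label{jac}
N^{-p}\leq N^{-k-1}\leq J\,(t\circ R_a)^{k-n}\,.
\end{equation}
The function $\varphi=(W\circ\gamma)^p$ is integrable on $T$ and bounded near $T\cap S$. So there is $t_0>0$ such that $T\cap\{\varphi>M\}\subset\{t\geq t_0\}$ for all large $M$. Now $I_a\leq C'(\varphi\circ R_a)N^{-p}$. Where $\varphi\circ R_a\leq M$, this is bounded by the integrable function $C'M(1-t)^{-p}$. By~\eqref{jac}, its integral over the rest of $T$ is at most
\[
C'\,t_0^{k-n}\int_{T\cap\{\varphi>M\}}\varphi\,.
\]
This does not depend on $a$ and tends to $0$ as $M\to\infty$.
\end{proof}

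We shall use the triangulation in a random position. Let $h$ be affine on each $T$, with value at each vertex equal to $c$ times the largest diameter of a simplex containing it. For $z$ in the unit ball, put
\[
\tau_z(x)=x+h(x)z\,,\qquad\widehat T=\bigcup_z\tau_z(T)\,.
\]
If $c=c(n)$ is small, $h$ extends by zero to a $\frac12$-Lipschitz function on $\R^n$. So the maps $\tau_z$ are uniformly bi-Lipschitz, piecewise affine homeomorphisms of $\Omega$, and the sets $\widehat T$ have bounded overlap. Let $\mathbb E$ denote the average over $z$. For every Borel function $\varphi\geq0$, every $x\in T$ and every $y\in\Omega$,
\begin{equation}\label{average}
\mathbb E\,\varphi(\tau_z(x))\leq\frac C{|T|}\int_{\widehat T}\varphi\,,\qquad\qquad\mathbb E\,W(\tau_z^{-1}(y))^p\leq C\,.
\end{equation}
The first inequality is clear. For the second, if $x=\tau_z^{-1}(y)$ then $h(x)$ is comparable to $h(y)$, and $z=(y-x)/h(x)$ is a $C/h(y)$-Lipschitz function of $x$. Thus the average is at most $Ch(y)^{-n}\sum_{\widehat T\ni y}\int_TW^p$, and~\eqref{integrable} applies.

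\section{Approximation of bi-Sobolev homeomorphisms}\label{approx}

The three theorems follow from the next result.

\begin{prop}\label{core}
Let $(f,w)$ be an admissible pair as in {\rm(I)} or {\rm(II)}. For every weight $\Lambda$ there is a diffeomorphism $v$ of $\Omega$ with
\[
d_p(v,f)+d_q(v^{-1},w)<1\,.
\]
In case {\rm(I)}, we also have $|v-\id|\leq\rho/2$ and $|v^{-1}-\id|\leq\rho/2$.
\end{prop}
\begin{proof}
By Lemma~\ref{smoothing}, it suffices to find $v\in\G$ with arbitrarily small error, and with $|v-\id|\leq Cr$ in case (I).

\smallskip\noindent{\bf Step I.} \emph{The boxes and the triangulation.}

Apply Proposition~\ref{model} with a small $\delta$. Choose boxes
\[
Q_i^0\Subset Q_i^1\Subset Q_i^2\Subset Q_i^3\Subset Q_i\,,
\]
and put $Q^j=\bigcup_iQ_i^j$ and $Q^{*j}=\bigcup_iA_i(Q_i^j)$. We take $Q_i^0$ so large that
\begin{equation}\label{outside}
\int_{\Omega\setminus Q^0}\Lambda\big(1+r^p+|DF|^p+|Df|^p\big)<2\delta\,,
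\end{equation}
and that the symmetric inequality holds outside $Q^{*0}$.

Choose $\T$ so fine that, on each $\widehat T$, the weight $\Lambda$ varies by a factor at most $2$ and $\diam\widehat T\leq r$. In case (II), we also require that $f$ and $w$ oscillate by at most $1$ on $\widehat T$. Finally, we require for $j\leq2$ that if $\widehat T$ meets $Q_i^j$ then it lies in $Q_i^{j+1}$, and similarly in the target.

Let $a_0$ be affine on each $T$, equal to $1$ at the vertices in $Q^2$ and to $0$ at the others. Define $b_0$ in the same way from $Q^{*2}$. Let $\T'$ consist of the simplices with $\widehat T\not\subset Q^1$; for these, $\widehat T\cap Q^0=\emptyset$.

\smallskip\noindent{\bf Step II.} \emph{The position of the skeleta.}

For $z,z^*$ in the unit ball, write $\tau=\tau_z$, $\sigma=\tau_{z^*}$, $X=\tau(S)$ and $Y=\sigma(S)$. Condition~\eqref{generic} holds for almost every $(z,z^*)$. Indeed, the values of $z$ for which $X$ meets $\Sigma$ are of the form $(y-x)/h(x)$, with $x\in S$ and $y\in\Sigma$. They form a set of dimension at most $k+n-m<n$. For any other $z$, the values of $z^*$ for which $F(X)$ meets $Y$ form in the same way a set of dimension at most $2k<n$. The other two conditions are symmetric.

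Consider the function
\[
I(x)=W\big(\sigma^{-1}(F(x'))\big)^p\,\frac{\big(1+|DF(x')|\big)^p}{(1-t(x))^{p}}\,,\qquad\text{where } x'=\tau(R_{a_0}(x))\,.
\]
Average it first in $z^*$ and then in $z$. By~\eqref{average}, \eqref{integrable} and~\eqref{outside}, the mean value of $\sum_{T\in\T'}\int_T\Lambda I$ is at most $C\delta$. By the Markov inequality, we can thus fix $(z,z^*)$ satisfying~\eqref{generic} and
\begin{equation}\label{choice}
\sum_{T\in\T'}\int_T\Lambda I\leq C\delta\,,
\end{equation}
together with the symmetric inequality for $G$, $q$ and $b_0$.

Let $g$ be given by Proposition~\ref{realize} with $Q_i'=Q_i^3$. We take the approximation so fine that, on $X$,
\begin{equation}\label{onX}
|g-F|\leq r\,,\qquad|D_Xg|\leq C(1+|DF|)\,,\qquad W(\sigma^{-1}\circ g)\leq2\,W(\sigma^{-1}\circ F)\,,
\end{equation}
where $D_X$ is the tangential derivative. We require the symmetric bounds for $g^{-1}$ on $Y$. In particular, $\gamma=\sigma^{-1}\circ g\circ\tau$ satisfies $\gamma(S)\cap S=\emptyset$.

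\smallskip\noindent{\bf Step III.} \emph{The approximating map.}

Define $a$ and $b$ by replacing the zero vertex values of $a_0$ and $b_0$ with small positive numbers, and put
\[
v=\sigma\circ R_b^{-1}\circ\gamma\circ R_a\circ\tau^{-1}
=(\sigma R_b\sigma^{-1})^{-1}\circ g\circ(\tau R_a\tau^{-1})\,.
\]
The two maps in parentheses are the maps of Lemma~\ref{collapse} for the moved triangulations, so $v\in\G$. By construction $v=A_i$ on $Q_i^1$, and $|v-\id|\leq Cr$ in case (I). By~\eqref{DR},
\begin{equation}\label{decouple}
|Dv|^p\circ\tau\leq CI_a\,,
\end{equation}
and the right-hand side does not depend on $b$.

Fix $T\in\T'$, and let $a\to a_0$ at its vertices. Then $R_a\to R_{a_0}$ in the interior of $T$. We claim that
\begin{equation}\label{limsup}
\limsup I_a\leq CI\qquad\text{almost everywhere in }T\,.
\end{equation}
If $a_0\not\equiv0$ on $T$, then $\widehat T$ lies in some $Q_i^3$, where $g=F=A_i$. In this case the claim follows from~\eqref{DR}. If $a_0\equiv0$ on $T$, then $R_a\to\xi$ and $DR_a\to D\xi$ in the interior of $T$. For almost every $x$, the map $g$ is smooth near $x'=\tau(\xi(x))\in X$. Since $\tau$ is affine on $T$,
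\[
D(g\circ\tau\circ R_a)(x)\longrightarrow Dg(x')\,D(\tau\circ\xi)(x)\,.
\]
The range of $D(\tau\circ\xi)$ is tangent to $X$, so this limit has norm at most $C|D_Xg(x')|/(1-t(x))$. Now~\eqref{limsup} follows from~\eqref{onX}.

The equi-integrability in Lemma~\ref{collapse} allows us to integrate~\eqref{limsup}. Moreover, $v(\tau(x))$ lies in the same simplex of $\sigma(\T)$ as $g(\tau(R_a(x)))$. The latter point converges boundedly to $g(x')$, which is within $Cr$ of $f(\tau(x))$. Together with~\eqref{decouple}, this gives
\[
\limsup_{a\to a_0}\ \sup_b\int_{\tau(T)}\Lambda\big(|v-f|^p+|Dv|^p\big)\leq C\int_T\Lambda\,(r^p+I)\,.
\]
Each vertex belongs to finitely many simplices. So we can fix $a>0$ for which all these inequalities hold without the limit, up to errors whose sum is less than $\delta$. By~\eqref{outside} and~\eqref{choice}, the contribution of $\Omega\setminus Q^1$ to $d_p(v,f)$ is at most $C\delta$. The contribution of $Q^1$, where $v=F$, is less than $\delta$ by Proposition~\ref{model}~(iii).

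We have found $a$ such that $d_p(v,f)\leq C\delta$ for every $b$. Symmetrically, there is $b$ such that $d_q(v^{-1},w)\leq C\delta$ for every $a$. These two choices conclude the proof.
\end{proof}

In all three theorems, the necessity follows from Lemma~\ref{necessary}. For Theorem~\ref{A}, we pass to a subsequence with constant orientation and reflect the target if needed. In the other two, the approximating maps are sense-preserving, by fine closeness or because of their boundary values. We now prove the sufficiency.

\begin{proof}[Proof of Theorem~\ref{A}]
There are Lipschitz diffeomorphisms $\phi:\R^n\to\Omega$ and $\psi:\R^n\to\Delta$. Indeed, it is enough to precompose any diffeomorphism with the inverse of $x\mapsto L(|x|)x$, for a sufficiently large, smooth, non-decreasing function $L$ which is constant near $0$. We choose the orientation of $\psi$ so that $f=\psi^{-1}\circ u\circ\phi$ has non-negative Jacobian. By Lemma~\ref{automatic}, $(f,f^{-1})$ is an admissible pair as in (II).

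Let $v$ be given by Proposition~\ref{core}, and consider $\psi\circ v\circ\phi^{-1}$, whose inverse is $\phi\circ v^{-1}\circ\psi^{-1}$. Composition on the left with a smooth Lipschitz map is continuous in the Sobolev spaces on each unit cube of $\R^n$. So, if $\Lambda$ is large enough on each cube, the errors in~\eqref{conv} corresponding to the cubes have arbitrarily small sum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Choose a gauge $\rho$ with $\rho<\eps^*\circ u$, and so small that $|x'-x|\leq\rho(x)$ implies $|u(x')-u(x)|<\eps(x)$. Since $u$ is smoothable, there is a sense-preserving diffeomorphism $g_0:\Omega\to\Delta$ such that $f=g_0^{-1}\circ u$ satisfies $|f-\id|\leq\kappa\rho/2$. Then $(f,f^{-1})$ is an admissible pair as in (I).

Let $v$ be given by Proposition~\ref{core}. The map $f^{-1}\circ v$ and its inverse move points by at most $\rho$. Hence $g_0\circ v=u\circ(f^{-1}\circ v)$ satisfies~\eqref{fine}. On each Whitney cube of $\Omega$, the values of $v$ lie in a compact set independent of $\Lambda$. So the Sobolev estimate for $g_0\circ v$ and its inverse follows, as above, by taking $\Lambda$ large enough.
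\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Extend $f$ and $w$ by the identity, and replace them by $\lambda f(x/\lambda)$ and $\lambda w(x/\lambda)$, with $\lambda<1$ close to $1$. This preserves admissibility and changes the maps little. So we may assume that $f$ and $w$ send $\lambda\overline B$ into itself and are the identity outside it.

The pair is then as in (I) on the ball $B'$ of radius $s=1+2/\kappa$, with $\rho(x)=s-|x|$. Proposition~\ref{core} gives diffeomorphisms $v_j$ of $B'$ which extend continuously as the identity on $\partial B'$, with $v_j\to f$ and $v_j^{-1}\to w$. Let $\Theta:\overline B\to\overline{B'}$ be a radial diffeomorphism equal to the identity on $\lambda\overline B$. Conjugation by $\Theta$ leaves $f$ and $w$ unchanged, so the maps $\Theta^{-1}\circ v_j\circ\Theta$ are the required approximations.
\end{proof}

\begin{remark}
The approximations in Theorem~\ref{A} have the orientation given by the sign of $J_u$, whatever the orientation of $u$. For $W^{1,p}$ homeomorphisms in dimension four, the two can be opposite~\cite{CDH}. Such a mismatch excludes approximations with the same orientation as $u$, and in particular those which converge uniformly or take the boundary values of $u$ continuously. This accounts for the different sign conditions in Theorems~\ref{A} and~\ref{B}.
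\end{remark}

\begin{remark}\label{sharp}
Theorem~\ref{C} fails for $p=m$ and $q=n-1-m\leq m$. Let $f$ and $w$ be the retractions $\xi$ onto the $p$-skeleton and the $q$-skeleton of a Whitney triangulation of $B$. They belong to $W^{1,p}$ and $W^{1,q}$ and have identity traces. Their ranks are at most $p<n-q$ and $q<n-p$, so the pair is admissible.

Let $\alpha$ be a $p$-form and $\beta$ a $q$-form, both smooth and compactly supported in $B$. Every sense-preserving diffeomorphism satisfies
\[
\int_Bv^*\alpha\wedge d\beta=(-1)^{p+1}\int_Bd\alpha\wedge(v^{-1})^*\beta\,,
\]
and this identity passes to strong limits. For our pair, $f^*\alpha=0$ whenever $\alpha$ vanishes near the $p$-skeleton. So, if the pair were a limit, $w^*\beta$ would be closed outside this skeleton, in the sense of distributions.

Now take a $(q+1)$-simplex $\sigma$ and a form $\beta$ with $\int_{\partial\sigma}\beta\neq0$. In the interior of an $n$-simplex containing $\sigma$, consider a small $q$-sphere linking the dual cell of $\sigma$. The map $w$ is Lipschitz near this sphere and sends it onto $\partial\sigma$ with degree $\pm1$. The integral of $w^*\beta$ over the sphere is therefore not zero, a contradiction.
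\end{remark}

\end{document}
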